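\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\SLE}{\mathrm{SLE}_6}

\title{\bf The number of crossings for critical percolation\\
in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The formulae of Cardy and Watts give the probabilities that critical
percolation crosses a rectangle in one direction and in both. We find the
whole law of the number of crossings. In the scaling limit of site
percolation on the triangular lattice, the probability of $j$ disjoint
crossings, and that of $k$ distinct crossing clusters, is an explicit finite
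sum of Dotsenko--Fateev integrals, for all $j$, $k$ and every aspect ratio.
The first three integrals give the probabilities of Cardy and Watts. We
deduce a closed formula for two disjoint crossings, and the constant in
Aizenman's law $e^{-ck^2}$ for $k$ crossing clusters.
\end{abstract}

\section{Introduction}

Two of the crossing probabilities measured by Langlands et al.\ \cite{LPPS}
are known exactly. Cardy \cite{Cardy92} found the horizontal crossing
probability $\pi_h$, and Smirnov \cite{Smirnov} proved his formula on the
triangular lattice. Watts \cite{Watts} found the probability $\pi_{hv}$ of
simultaneous horizontal and vertical crossings, and proofs were given by
Dub\'edat \cite{DubWatts} and by Schramm (see \cite{ShW}).

Both are statements about the number of horizontal crossings, since
$\pi_h-\pi_{hv}$ is the probability that there is one of each colour. The
mean of the number $N$ of open crossing clusters is also known
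\cite{Cardy00,HS}, and is tied to Watts' formula \cite{Maier,SKZ}. For
$\PP(N\ge k)$ with $k\ge2$ we know only of bounds and asymptotics. Aizenman
\cite{Aiz} bounded it on both sides by expressions of the form $e^{-ck^2}$.
Cardy \cite{Cardy98} predicted its rate of decay for long rectangles, which
was proved in \cite{LSW,SW}, and he asked for an integral representation at
finite aspect ratio. There are exact results for annuli \cite{Cardy02,SXZ}
and for polygons with alternating boundary conditions \cite{DubEuler,FSKZ},
but they do not give this probability.

Here we find such a representation for every $k$. The argument has three
steps.
\begin{enumerate}
\item Write the probability $P_j$ of $j$ disjoint crossings as $K^j1$, for an
operator $K$ built from $\SLE$. This is known \cite{LSW,SW}.
\item Give a differential equation and boundary conditions which imply a
relation $f=Kg$.
\item Find Coulomb gas integrals $G_0,G_1,G_2,\dots$ whose linear span is
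preserved by $K$, and compute the action of $K$ on them.
\end{enumerate}
The result is Theorem~\ref{thm:main}. Its first cases are
\[
P_1=G_1,\qquad P_2=G_2-G_4,\qquad \PP(N\ge2)=P_3=G_3-G_5+G_7 .
\]
We also obtain $\pi_{hv}=G_1-2G_2+2G_3$, which is an expression of the
Dotsenko--Fateev kind that was sought in \cite{Watts}.

The tools come from earlier work. The integrals are those of Dotsenko and
Fateev \cite{DF}, and screening was brought into SLE by Dub\'edat
\cite{DubEuler}. Step 2 adapts the reflecting boundary conditions of
\cite{LSWone}; Miller and Werner \cite{MW} have recently solved related
boundary problems for the backbone exponent and the annulus. Rectangle
amplitudes of loop models were related to conformal blocks in \cite{BJS}. The
new ingredient is step 3.

\section{Critical percolation and $\SLE$}
\label{sec:sle}

Consider critical site percolation on the triangular lattice, in a piecewise
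smooth Jordan domain whose boundary is divided into left, bottom, right and
top sides. Map the domain conformally to the upper half-plane $\mathbb H$, so
that the left and right sides become $[a,b]$ and $[c,d]$ with $a<b<c<d$. We
use the notation
\[
\eta=\frac{(b-a)(d-c)}{(c-a)(d-b)},\qquad
B=\frac{\Gamma(1/3)^2}{\Gamma(2/3)},\qquad
\lambda=\frac{\sqrt3}{4\pi}.
\]
Cardy's formula is $\pi_h(\eta)=B^{-1}\int_0^\eta[t(1-t)]^{-2/3}\,dt$.

A crossing will always join the left side to the right. Let $P_j(\eta)$ be
the limit, as the mesh tends to zero, of the probability that there are at
least $j$ disjoint open crossings. Probabilities involving $N$ are understood
in the same limit.

Let $\gamma$ be chordal $\SLE$ in $\mathbb H$ from $b$ to $\infty$, with
Loewner maps $g_t$ and driving function $w_t$. Let $\sigma$ be the first time
it hits $(-\infty,a]\cup[c,\infty)$. For $t<\sigma$ let $a_t,c_t,d_t$ be the
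images of $a,c,d$ under $g_t$, let $b_t$ be the left end of the image of the
hull, and let $\eta_t$ be the cross ratio of $a_t,b_t,c_t,d_t$. Thus $\eta_t$
describes the unexplored domain, with what remains of the left and right
sides. Define
\begin{equation}
Kg(\eta)=\EE\bigl[\,g(\eta_\sigma)\,;\ \gamma(\sigma)\in(c,d)\,\bigr].
\end{equation}
We take three facts from the literature.

\smallskip\noindent
{\it Changing colours} (\cite{ADA}; \cite[Remark 2]{SW}). The probability
that there exist $j$ disjoint crossings, with prescribed colours in a
prescribed order, does not depend on the colours. There are $k$ distinct open
crossing clusters exactly when there are $2k-1$ crossings of alternating
colours, the lowest being open. Hence
\begin{equation}\label{eq:N}
\PP(N\ge k)=P_{2k-1}.
\end{equation}

\noindent
{\it The recursion} (\cite[Section 5]{LSW}; \cite[Section 3.1]{SW}). The
limits $P_j$ exist, depend only on $\eta$, and satisfy
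\begin{equation}\label{eq:rec}
P_0=1,\qquad P_j=KP_{j-1};\qquad\text{in particular } K1=\pi_h .
\end{equation}
The exploration path finds the lowest crossing, and the other $j-1$ must lie
in the unexplored domain above it. In \cite{SW} this is written for a
half-annulus. It rests on the convergence of the exploration path and of the
domains it cuts out \cite{Smirnov}, proved in detail for Jordan domains in
\cite{CN}. The percolation model enters our main theorem only through
\eqref{eq:N} and \eqref{eq:rec}.

\smallskip\noindent
{\it Basic properties of $\SLE$} (see \cite{RS,DubWatts}). Almost surely
$\gamma$ is continuous, $\sigma<\infty$ and $\gamma(\sigma)\notin\{a,c,d\}$.
Each of $a_t,b_t,c_t,d_t$ is absolutely continuous and solves
$\dot x=2/(x-w_t)$. The process $(w_t-b_t)/\sqrt6$ is an instantaneously
reflecting Bessel process of dimension $5/3$. In particular its zero set has
Lebesgue measure zero, and $(w_t-b_t)^{1/3}$ is a submartingale.

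\smallskip
It follows that, for almost every $t<\sigma$,
\[
\frac{d}{dt}\log\eta_t
=-2\Bigl(\frac1{a_t-w_t}-\frac1{d_t-w_t}\Bigr)
   \Bigl(\frac1{b_t-w_t}-\frac1{c_t-w_t}\Bigr)<0 .
\]
So $\eta_t$ decreases. For each $\eta_0<1$ the operator $K$ therefore acts on
bounded measurable functions on $(0,\eta_0]$, with norm $\pi_h(\eta_0)<1$.

\section{Boundary conditions for $P_j$}

We shall not need the kernel of $K$. It is enough to recognise pairs $f,g$
with $f=Kg$, and we do this with a function of one more point $w$, placed on
the bottom side.

\begin{lemma}\label{lem:bc}
Let $F(a,b,w,c,d)$ be smooth for $a<b<w<c<d$, and invariant under M\"obius
maps that preserve this order. Suppose that
\begin{equation}\label{eq:pde}
3\,\partial_w^2F+\sum_{x\in\{a,b,c,d\}}\frac{2}{x-w}\,\partial_xF=0 ,
\end{equation}
and that, for some $f\in C^1(0,1)$ and $g\in C(0,1)$,
\begin{itemize}
\item[\rm(A)] $F=f(\eta)+O\bigl((w-b)^{3/4}\bigr)$ as $w\downarrow b$;
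\item[\rm(B)] $F\to g(\eta)$ as $w\uparrow c$;
\item[\rm(C)] $\sup_w|F|\to0$ as $\eta\to0$;
\end{itemize}
where {\rm(A)} and {\rm(B)} hold locally uniformly in $(a,b,c,d)$. Then
$f=Kg$.
\end{lemma}

\begin{proof}
Extend $F$ continuously to $b\le w\le c$, and put
$F_t=F(a_t,b_t,w_t,c_t,d_t)$, so that $F_0=f(\eta)$. Since $\eta_t\le\eta$,
continuity and (C) show that $F_t$ is bounded. Let $\sigma_k$ be the first
time at which $t+|a_t|+|d_t|\ge k$, or one of $b_t-a_t$, $c_t-w_t$, $d_t-c_t$
is at most $1/k$. Then $\sigma_k\uparrow\sigma$. We first show that
$\EE F_{\sigma_k}=F_0$.

Put $X_t=w_t-b_t$ and fix $\varepsilon>0$. Cut $[0,\sigma_k]$ at the
successive stopping times at which $X$ reaches $\varepsilon$, returns to $0$,
reaches $\varepsilon$ again, and so on. The pieces are alternately rising and
falling. By the upcrossing inequality for $X^{1/3}$, their expected number is
$O(\varepsilon^{-1/3})$.

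On a falling piece, $F_t$ is a bounded martingale by It\^o's formula and
\eqref{eq:pde}. The total increment over the falling pieces thus has mean
zero. On a rising piece $X\le\varepsilon$, so by (A) the increments of $F_t$
and $f(\eta_t)$ differ by $O(\varepsilon^{3/4})$. Therefore
\[
|\EE F_{\sigma_k}-F_0|\le C_k\,\varepsilon^{3/4-1/3}
+C_k\,\EE\int_0^{\sigma_k}\mathbf 1_{\{X_t\le\varepsilon\}}\,|\dot\eta_t|\,dt .
\]
The integral is at most $1$. It tends to zero with $\varepsilon$, because the
zero set of $X$ has measure zero. Hence $\EE F_{\sigma_k}=F_0$.

Now let $t\uparrow\sigma$. If $\gamma(\sigma)\in(c,d)$, then $c$ is swallowed
while $a$ and $d$ are not. As $c_t-b_t$ increases, we have
$a_\sigma<b_\sigma<w_\sigma=c_\sigma<d_\sigma$, and (B) gives
$F_t\to g(\eta_\sigma)$. Otherwise $\gamma(\sigma)\notin[a,d]$. Every path
from $[a,b)$ to $[c,d]$ in $\mathbb H\setminus\gamma[0,t]$ must then meet the
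segment $[\gamma(t),\gamma(\sigma)]$, which shrinks to the point
$\gamma(\sigma)$. The extremal length of this family of paths tends to
infinity, so $\eta_t\to0$, and (C) gives $F_t\to0$. Bounded convergence
finishes the proof.
\end{proof}

\section{Differential equations for Coulomb gas integrals}

\subsection{The integrals}

Given charges $e_\alpha$ at distinct real points $x_\alpha$, put
\[
\Phi=\prod_{\alpha<\beta}|x_\alpha-x_\beta|^{e_\alpha e_\beta/3},
\qquad h(e)=\frac{e(e-1)}6 .
\]
The charges $0$ and $1$ have weight $h=0$. The charges $3$ and $-2$ have
weight $h=1$; they are the two screening charges of \cite{DF} at central
charge zero. {\it The total charge will always be $1$.} A real M\"obius map
$\varphi$ satisfies
$|\varphi(x)-\varphi(y)|^2=|\varphi'(x)\varphi'(y)|\,|x-y|^2$, and so it
multiplies $\Phi$ by $\prod_\alpha|\varphi'(x_\alpha)|^{-h(e_\alpha)}$.
Integrating over the positions of all the screening charges therefore gives a
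M\"obius invariant.

Put charges $e=(e_a,e_b,e_c,e_d)\in\{0,1\}^4$ at the corners $a,b,c,d$. Put
charges $3$ at points $v_1,\dots,v_n$ of the left side, and charges $-2$ at
points $u_1,\dots,u_m$ of the right side, where $e_a+e_b+e_c+e_d+3n-2m=1$.
Define
\begin{equation}\label{eq:G}
G^{\,e}_{n,m}=\lambda^nB^{\,n-m}
\int_{a<v_1<\dots<v_n<b}\ \int_{c<u_1<\dots<u_m<d}\Phi\ du\,dv .
\end{equation}
The only possible singular factors are $(u_i-c)^{-2/3}$ and $(d-u_i)^{-2/3}$.
So the integral converges, and it is a smooth function of $\eta$. The
M\"obius involution exchanging $a$ with $b$ and $c$ with $d$ gives
\begin{equation}\label{eq:flip}
G^{(e_a,e_b,e_c,e_d)}_{n,m}=G^{(e_b,e_a,e_d,e_c)}_{n,m}.
\end{equation}

We need two kinds of five-point function, both with $n\ge1$.
\begin{itemize}
\item A function of {\it type I} is given by the right side of \eqref{eq:G},
with corner charges $(e_a,0,e_c,e_d)$ and an extra charge $1$ at $w\in(b,c)$.
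\item A function of {\it type II} is $B^{-1}$ times the right side of
\eqref{eq:G}, with corner charges $(0,1,0,e_d)$, an extra charge $1$ at $w$,
and an extra charge $-2$ at a point $z$ which is integrated over $(b,w)$.
\end{itemize}
The extra charges count towards the total. Both types are M\"obius invariant.
They are smooth, as one sees by rescaling each interval of integration to
$[0,1]$.

\begin{lemma}\label{lem:pde}
Functions of types I and II satisfy \eqref{eq:pde}.
\end{lemma}

\begin{proof}
This is the usual screening argument. Let $\alpha$ run over the charges other
than $w$, and put $r_\alpha=1/(x_\alpha-w)$ and $\xi(x)=2/(x-w)$. Then
\begin{align*}
3\,\partial_w^2\Phi/\Phi
&=\tfrac13\Bigl(\sum_\alpha e_\alpha r_\alpha\Bigr)^2
  -\sum_\alpha e_\alpha r_\alpha^2,\\
\sum_\alpha\xi(x_\alpha)\,\partial_\alpha\Phi/\Phi
&=\tfrac23\sum_\alpha e_\alpha r_\alpha^2
  -\tfrac23\sum_{\alpha<\beta}e_\alpha e_\beta r_\alpha r_\beta .
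\end{align*}
The sum of the right sides is $2\sum_\alpha h(e_\alpha)r_\alpha^2$, and so
\begin{equation}\label{eq:null}
3\,\partial_w^2\Phi+\sum_\alpha
\bigl(\xi(x_\alpha)\partial_\alpha+h(e_\alpha)\xi'(x_\alpha)\bigr)\Phi=0 .
\end{equation}
In type II, continue $\Phi$ analytically in $z$, and replace $(b,w)$ by a
contour which leaves $b$ along the real axis, circles $w$ once and returns.
This multiplies the integral by the nonzero constant $1-e^{-4\pi i/3}$. In
both types all contours now stay away from $w$, so $\partial_w^2$ may be
taken under the integral.

Keep $w$ fixed, move the corners by the map $x\mapsto x+t\xi(x)$, and make
the same substitution in every variable of integration. Each difference
$x_\alpha-x_\beta$ is multiplied by $1-2tr_\alpha r_\beta$, and the
$r_\alpha$ are bounded. We may therefore differentiate under the integral at
$t=0$. This shows that the sum in \eqref{eq:pde} is the integral of the sum
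in \eqref{eq:null}, the terms in $\xi'$ coming from the Jacobian.
\end{proof}

\subsection{The action of $K$}

\begin{proposition}\label{prop:K}
Let $n\ge1$ and $p,q\in\{0,1\}$. Whenever the total charge is $1$,
\begin{align}
G^{(p,1,0,q)}_{n,m}&=K\,G^{(p,0,1,q)}_{n,m},\label{eq:K1}\\
G^{(p,1,1,q)}_{n,m}&=K\,G^{(p,0,0,q)}_{n,m-1},\label{eq:K2}\\
G^{(0,0,0,q)}_{n,m}&=K\Bigl(G^{(0,1,1,q)}_{n,m+1}
                      +G^{(1,1,1,q)}_{n-1,m}\Bigr).\label{eq:K3}
\end{align}
\end{proposition}

By the two lemmas, it is enough to check (A), (B) and (C) for a suitable $F$.
All the bounds used for (A) and (B) below are locally uniform in the corners.
For (C) we take $(a,b,c,d)=(-s,0,1,2)$ and let $s\to0$.

\begin{proof}[Proof of \eqref{eq:K1} and \eqref{eq:K2}]
Let $F$ be of type I with corner charges $(p,0,e_c,q)$. Every factor
containing $w$ is smooth up to $w=b$; in particular the factors $w-v_k$ occur
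to the first power. Hence $F=G^{(p,1,e_c,q)}_{n,m}+O(w-b)$, which gives (A).

If $e_c=0$, then $(u_i-w)^{-2/3}\le(u_i-c)^{-2/3}$, and dominated convergence
gives (B) with $g=G^{(p,0,1,q)}_{n,m}$.

If $e_c=1$, put $x=c-w$. The region $u_1>(c+d)/2$ contributes $O(x^{1/3})$.
In the rest, substitute $u_1=c+xy$. The mutual factors of $w,c,u_1$, together
with $du_1$, become $[y(1+y)]^{-2/3}dy$, whose integral over $(0,\infty)$ is
$B$. These three charges add up to zero. Their interaction with $u_i$, for
$i\ge2$, is
\[
(u_i-u_1)^{4/3}(u_i-c)^{-2/3}(u_i-w)^{-2/3},
\]
which is at most $1$ and tends to $1$ as $x\to0$. Their interaction with each
remaining charge is bounded and also tends to $1$. Dominated convergence
gives (B) with $g=G^{(p,0,0,q)}_{n,m-1}$, the factor $B$ being absorbed in
the normalisation of \eqref{eq:G}.

For (C), every factor containing $a$ or some $v_k$ is bounded, and the $v_k$
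range over a set of volume at most $s^n$. The integral of the other factors
over the $u_i$ is bounded uniformly in $w$, by the bounds just used for (B).
So $F=O(s^n)$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:K3}]
Let $F$ be of type II with $e_d=q$. Put $x=w-b$, $z=b+\theta x$ and
$t_k=b-v_k$. The mutual factors of $b,z,w$, together with $dz$, become
$[\theta(1-\theta)]^{-2/3}d\theta$, which has total mass $B$. The interaction
of these three charges with $d$ and the $u_i$ is $1+O(x)$ as $x\to0$. Their
interaction with $v_k$ is $R_k=t_k(t_k+x)/(t_k+\theta x)^2$. With
$\nu=1/(4n)$ we have
\begin{equation}\label{eq:R}
|R_k-1|=\frac{|(1-2\theta)xt_k-\theta^2x^2|}{(t_k+\theta x)^2}
\le\frac{x}{t_k+\theta x}\le x^{1-\nu}\,\theta^{-\nu}\,t_k^{\nu-1}.
\end{equation}
The function $t_k^{\nu-1}$ is integrable, and so is
$\theta^{-n\nu}[\theta(1-\theta)]^{-2/3}$. Since $1-\nu\ge3/4$, we obtain (A)
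with $f=G^{(0,0,0,q)}_{n,m}$.

Combining \eqref{eq:R} with $(u_i-w)^{-2/3}\le(u_i-c)^{-2/3}$ gives
$F=O(s^{n\nu})$ uniformly in $w$, which is (C). The same bounds give (B) by
dominated convergence, with
\[
g=\lambda^nB^{\,n-m-1}\,Y .
\]
Here $Y$ is the integral of $\Phi$, with corner charges $(0,1,1,q)$, over the
ordered $v_k$, the ordered $u_i$, and $z\in(b,c)$.

It remains to move $z$ off the bottom side. Fix the $v_k$ and $u_i$. The
factors of $\Phi$ which contain $z$ make up $|H(z)|$, where
\[
H(z)=(b-z)^{-2/3}(c-z)^{-2/3}(d-z)^{-2q/3}
\prod_{i=1}^m(u_i-z)^{4/3}\prod_{k=1}^n(z-v_k)^{-2}.
\]
We take the branch which is analytic in $\mathbb H$ and positive for real
$z<b$. Since $q+3n-2m=1$, the exponents at $b,c,d$ and the $u_i$ add up to
$2n-2$. Hence $H$ is real for $z>d$, and $H=O(|z|^{-2})$ at infinity. Its
argument is $2\pi/3$ on $(b,c)$, and $4\pi(1-i)/3$ on $(u_i,u_{i+1})$, where
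$u_0=c$ and $u_{m+1}=d$. Integrate $H$ along the real axis, passing above the
poles. The imaginary part of Cauchy's theorem reads
\begin{equation}\label{eq:cauchy}
\frac{\sqrt3}2\int_b^c|H|\,dz
+\sum_{i=0}^m\sin\frac{4\pi(1-i)}3\int_{u_i}^{u_{i+1}}|H|\,dz
=\pi\sum_{k=1}^n\operatorname*{Res}_{z=v_k}H .
\end{equation}
Multiply by the remaining factors of $\Phi$, and integrate over the ordered
$v_k$ and $u_i$. The first term gives $\frac{\sqrt3}2Y$.

In the sum on the left, relabelling $z$ as one of the $u_i$ turns every
integral into the same one. It is the integral $Y_+$ in the definition of
$G^{(0,1,1,q)}_{n,m+1}$. The sines are $-\frac{\sqrt3}2,0,\frac{\sqrt3}2$,
repeated with period three. The condition $q+3n-2m=1$ forces $m\equiv0$ or
$1\pmod3$, so their sum is $-\frac{\sqrt3}2$.

For the residue at $v=v_k$, write $\Phi=\Phi_0\,U(v)^3U(z)^{-2}(z-v)^{-2}$.
Here $U(x)=\prod_\alpha|x-x_\alpha|^{e_\alpha/3}$, and both this product and
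$\Phi_0$ involve only the charges other than $v$ and $z$. The residue is
\[
\Phi_0\,U(v)^3\,(U^{-2})'(v)=-2\,\Phi_0\,U'(v).
\]
After summing over $k$, the point $v$ runs over all of $(a,b)$, while the
other $n-1$ points remain ordered. The function $U$ is absolutely continuous
on $[a,b]$, with $U'(v)=O((b-v)^{-2/3})$ and $U(b)=0$. So the integral over
$v$ is $2\Phi_0U(a)$, and $\Phi_0U(a)$ is the integrand with a charge $1$ at
$a$. The right side of \eqref{eq:cauchy} therefore gives $2\pi Y_-$, where
$Y_-$ is the integral in the definition of $G^{(1,1,1,q)}_{n-1,m}$.

We have shown that $\frac{\sqrt3}2(Y-Y_+)=2\pi Y_-$, that is,
$Y=Y_++Y_-/\lambda$. Hence $g=G^{(0,1,1,q)}_{n,m+1}+G^{(1,1,1,q)}_{n-1,m}$.
\end{proof}

\subsection{The crossing probabilities}

For $j\ge0$ let $G_j$ be the integral $G^{\,e}_{n,m}$ specified in
Table~\ref{tab:charges}. In every row $n=\lfloor(j+1)/3\rfloor$. The left
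side $[a,b]$ carries total charge $j+1$, and the right side $[c,d]$ carries
$-j$.

\begin{table}[ht]
\caption{The charges defining $G_j$, for $k=0,1,2,\dots$}
\label{tab:charges}
\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{|l|c|l|l|}
\hline
j&(e_a,e_b,e_c,e_d)&n&m\\ \hline\hline
6k  &(0,1,1,1)&2k  &3k+1\\
6k+1&(1,1,0,1)&2k  &3k+1\\
6k+2&(0,0,0,0)&2k+1&3k+1\\
6k+3&(0,1,1,0)&2k+1&3k+2\\
6k+4&(1,1,1,1)&2k+1&3k+3\\
6k+5&(0,0,0,1)&2k+2&3k+3\\ \hline
\end{array}
\]
\end{table}

Taking $(a,b,c,d)=(-\infty,0,1-\eta,1)$ gives $G_1=\pi_h$. The integral $G_0$
does not depend on $a$, and sending $b$ to $-\infty$ makes it a beta
integral. Thus
\begin{equation}\label{eq:first}
G_0=1,\qquad G_1=\pi_h,\qquad
G_2=\lambda\int_a^b\!\!\int_c^d\frac{du\,dv}{(u-v)^2}
   =\lambda\log\frac1{1-\eta}.
\end{equation}

\begin{theorem}\label{thm:main}
For every $j\ge1$ and $0<\eta<1$, the probability of at least $j$ disjoint
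open crossings is
\begin{equation}\label{eq:main}
P_j(\eta)=\sum_{l=0}^{j-1}(-1)^l
\binom{\lfloor(j+2l-1)/3\rfloor}{l}\,G_{j+2l}(\eta).
\end{equation}
The probability of at least $k$ distinct open crossing clusters is the case
$j=2k-1$. Conversely, for $j\ge2$ and $n=\lfloor(j+1)/3\rfloor$,
\begin{equation}\label{eq:inverse}
G_j=\sum_{l\ge0}\binom{n+l-1}{l}\,P_{j+2l}.
\end{equation}
\end{theorem}

\begin{proof}
We claim that for $j\ge1$
\begin{equation}\label{eq:chain}
G_j=\begin{cases}
KG_{j-1},& j\not\equiv2\pmod3,\\
K(G_{j-1}+G_{j+1}),& j\equiv2\pmod3 .
\end{cases}
\end{equation}
For $j=1$ this is $K1=\pi_h$. For $j\ge2$ we have $n\ge1$, and
Proposition~\ref{prop:K} applies. Modulo $6$, use \eqref{eq:K1} for
$j\equiv1$, \eqref{eq:K2} for $j\equiv0,3,4$, and \eqref{eq:K3} for
$j\equiv2,5$. The integrals on the right are then the neighbouring rows of
the table. For $j\equiv1,2,4$ the row $j-1$ is obtained after applying
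\eqref{eq:flip}.

By \eqref{eq:chain}, $KG_i=G_{i+1}$ unless $i\equiv1\pmod3$. In that case
$KG_i=G_{i+1}-KG_{i+2}=G_{i+1}-G_{i+3}$. Write $c(j,l)$ for the coefficient
in \eqref{eq:main}. It vanishes for $l\ge j$, and we set $c(j,-1)=0$. Formula
\eqref{eq:main} holds for $j=1$. If it holds for $j$, then the coefficient of
$G_{j+1+2l}$ in $P_{j+1}=KP_j$ is
\[
c(j,l)-\mathbf 1_{\{3\mid j+2l\}}\,c(j,l-1).
\]
If $3\nmid j+2l$, this equals $c(j+1,l)$, as the integer part is unchanged.
If $j+2l=3r$, it is
$(-1)^l\bigl[\binom{r-1}{l}+\binom{r-1}{l-1}\bigr]=(-1)^l\binom rl$, which is
again $c(j+1,l)$. This proves \eqref{eq:main}, and \eqref{eq:N} gives the
statement about clusters.

For $j\equiv2\pmod3$, \eqref{eq:chain} also gives $(1-K^2)G_j=KG_{j-1}$. Each
$G_j$ is bounded on $(0,\eta_0]$, by \eqref{eq:first} and (C), and there $K$
has norm less than $1$. By induction $G_j=(1-K^2)^{-n}K^j1$, and the binomial
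series gives \eqref{eq:inverse}.
\end{proof}

\section{Closed forms and asymptotics}

\subsection{Two disjoint crossings}

\begin{corollary}
The probability of at least two disjoint open crossings is
\begin{equation}\label{eq:P2}
P_2(\eta)=\frac{\sqrt3}{4\pi}\left[\bigl(1-\pi_h(\eta)\bigr)\log\frac1{1-\eta}
+\frac4B\int_0^\eta\log\frac1{1-t}\;\frac{dt}{[t(1-t)]^{2/3}}\right].
\end{equation}
\end{corollary}

\begin{proof}
We have $P_2=G_2-G_4$, and $G_4=K^2G_2$ by \eqref{eq:chain}. We first find a
shorter integral for $G_4$. By \eqref{eq:K1} and \eqref{eq:flip},
\[
G^{(1,1,0,0)}_{1,2}=KG^{(1,0,1,0)}_{1,2}=KG^{(0,1,0,1)}_{1,2}
=K^2G^{(0,0,1,1)}_{1,2}.
\]
In $G^{(0,0,1,1)}_{1,2}$, the integral over $u_1,u_2$ depends only on
$v,c,d$, and is M\"obius covariant with weights $1,0,0$. It is therefore a
constant times $(d-c)/[(c-v)(d-v)]$. Letting $v\to-\infty$ shows that the
constant is the Selberg integral $S_2(\frac13,\frac13,\frac23)=B$; see
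\eqref{eq:selberg}. Hence $G^{(0,0,1,1)}_{1,2}=G_2$ and
$G_4=G^{(1,1,0,0)}_{1,2}$.

Put $\ell=-\log(1-\eta)$ and take $(a,b,c,d)=(-\infty,0,1,e^\ell)$. Then
\[
G_4=\frac\lambda B\iint_{1<u_1<u_2<e^\ell}
\frac{(u_2-u_1)^{4/3}}{(u_1u_2)^{2/3}}
\int_0^\infty\frac{t\,dt}{(t+u_1)^2(t+u_2)^2}\;du_1\,du_2 .
\]
With $y=\log(u_2/u_1)$, the inner integral is
$[(u_1+u_2)y-2(u_2-u_1)]/(u_2-u_1)^3$. So
\[
G_4=\frac\lambda B\int_0^\ell(\ell-y)\,
\frac{2y\cosh(y/2)-4\sinh(y/2)}{(2\sinh(y/2))^{5/3}}\,dy .
\]
Let $p(y)=\pi_h(1-e^{-y})$, so that $Bp'(y)=(2\sinh(y/2))^{-2/3}$. The
fraction in the integrand is $-B(2p'+3yp'')=B(p-3yp')'$. Integrating by parts
twice,
\[
G_4=\lambda\int_0^\ell(p-3yp')\,dy
=\lambda\Bigl[\ell\,p(\ell)-4\int_0^\ell y\,p'(y)\,dy\Bigr].
\]
Subtracting this from $G_2=\lambda\ell$ gives \eqref{eq:P2}.
\end{proof}

As a check on the constants, let $\eta\to1$. The right side of \eqref{eq:P2}
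tends to $\frac{\sqrt3}{\pi}[\psi(\frac23)-\psi(\frac13)]=1$, where $\psi$ is
the digamma function.

\subsection{Long rectangles}

Take $(a,b,c,d)=(0,\eta,1,\infty)$ in \eqref{eq:G}, and substitute
$v_k=\eta t_k$ and $u_i=1/y_i$. Writing $\Delta$ for the Vandermonde
determinant, we get
\begin{equation}\label{eq:explicit}
\begin{split}
G_j={}&\lambda^nB^{\,n-m}\,\eta^{j(j+1)/6}(1-\eta)^{e_be_c/3}
\iint\frac{|\Delta(t)|^3\,|\Delta(y)|^{4/3}}{\prod_{k,i}(1-\eta t_ky_i)^2}\\
&\times\prod_{k=1}^n t_k^{e_a}(1-t_k)^{e_b}(1-\eta t_k)^{e_c}
\prod_{i=1}^m\bigl[y_i^{e_d}(1-y_i)^{e_c}(1-\eta y_i)^{e_b}\bigr]^{-2/3}
\,dt\,dy ,
\end{split}
\end{equation}
where the $t_k$ and the $y_i$ are each ordered in $(0,1)$. Thus $G_j$ is
$\eta^{j(j+1)/6}$ times a power series which converges for $|\eta|<1$.

At $\eta=0$ the integral factorises. By Selberg's formula (see \cite{FW}),
the integral of $|\Delta(t)|^{2\rho}\prod_k t_k^{\alpha-1}(1-t_k)^{\beta-1}$
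over $0<t_1<\dots<t_n<1$ is
\begin{equation}\label{eq:selberg}
S_n(\alpha,\beta,\rho)=\prod_{k=0}^{n-1}
\frac{\Gamma(\alpha+k\rho)\,\Gamma(\beta+k\rho)\,\Gamma((k+1)\rho)}
{\Gamma(\alpha+\beta+(n+k-1)\rho)\,\Gamma(\rho)} .
\end{equation}
The first term of \eqref{eq:main} dominates as $\eta\to0$, so we obtain the
amplitudes that go with the exponents of \cite{Cardy98,LSW,SW}.

\begin{corollary}
As $\eta\to0$, $P_j\sim A_j\,\eta^{j(j+1)/6}$, where, with the charges of
Table~\ref{tab:charges},
\[
A_j=\lambda^nB^{\,n-m}\;S_n\bigl(1+e_a,1+e_b,\tfrac32\bigr)\;
S_m\bigl(1-\tfrac23e_d,1-\tfrac23e_c,\tfrac23\bigr).
\]
For example, $A_2=\lambda$, $A_3=\lambda/10$ and $A_5=\lambda^2/2100$.
\end{corollary}

\subsection{Many crossings}

Aizenman \cite{Aiz} conjectured that $k^{-2}\log\PP(N\ge k)$ has a limit for
a rectangle of fixed shape; see also \cite[eq.~(2)]{SK}. We can now prove
this, with the value suggested by the Coulomb gas argument of \cite{Cardy98}.
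Let $L$ be the extremal distance between the left and right sides. For a
rectangle it is the width divided by the height.

\begin{corollary}
For every $L>0$,
\[
\lim_{j\to\infty}\frac{\log P_j}{j^2}=-\frac{\pi L}6,\qquad
\lim_{k\to\infty}\frac{\log\PP(N\ge k)}{k^2}=-\frac{2\pi L}3 .
\]
\end{corollary}

\begin{proof}
Let $\mu$ range over differences $\mu_1-\mu_2$ of probability measures on
$[a,b]$ and $[c,d]$, and put
$\mathcal E(\mu)=\iint\log\frac1{|x-y|}\,d\mu(x)\,d\mu(y)$. The complement of
the two intervals in the sphere is conformally equivalent to the annulus
$1<|z|<e^{\pi L}$. By the classical theorem on condensers
\cite[Chapter VIII]{ST}, $\min\mathcal E=\pi L$. The minimiser has density
proportional to $|(x-a)(x-b)(x-c)(x-d)|^{-1/2}$ on each interval.

We first apply the standard estimates for a logarithmic gas to $G_j$. Note
that $3n=j+O(1)$ and $2m=j+O(1)$. The prefactor in \eqref{eq:G} and the
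ordering of the variables contribute $e^{O(j\log j)}$. If the $v_k$ and $u_i$
are drawn independently from the minimiser, then
$\EE\log\Phi=-\pi Lj^2/6+O(j)$. The two densities have finite entropy, so
Jensen's inequality gives $\log G_j\ge-\pi Lj^2/6-O(j\log j)$.

For the upper bound, let $\mathcal E_R$ be the energy with the kernel
truncated from above at $R$. For large $R$ this affects only pairs of points
in the same interval. The mutual factors of the screening charges are then at
most $\exp(-j^2\mathcal E_R(\mu)/6+O_R(j))$, where $\mu$ is formed from their
two empirical measures. The other factors integrate to at most $e^{O(j)}$. By
weak compactness and monotone convergence,
$\min\mathcal E_R\to\min\mathcal E$ as $R\to\infty$. Hence
$j^{-2}\log G_j\to-\pi L/6$.

By \eqref{eq:inverse}, $P_j\le G_j$. Since $P_j$ decreases with $j$, the same
formula gives, for each $\varepsilon>0$,
\[
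G_j\le2^{\,n+\varepsilon j+1}P_j+\sum_{l>\varepsilon j}2^{\,n+l}\,G_{j+2l}.
\]
The last sum is at most $\exp(-\pi L(1+2\varepsilon)^2j^2/6+o(j^2))$, which
is $o(G_j)$. So $\log P_j=\log G_j+O(j)$. This proves the first limit, and
the second follows from \eqref{eq:N}.
\end{proof}

\section{Comparison with data and discussion}

We first compare with the known formulae. From \eqref{eq:inverse},
\[
G_2=P_2+P_4+P_6+\cdots,\qquad G_3=P_3+P_5+P_7+\cdots .
\]
Let $M$ be the number of crossing clusters of either colour. Their colours
alternate, and the two colours are symmetric, so
$2P_j=\PP(M\ge j)+\PP(M\ge j+1)$. As $P_j\le\pi_h^{\,j}$, this gives
$\PP(M\ge2)=2(P_2-P_3+P_4-\cdots)$. An open path joins the top to the bottom
exactly when there is no closed crossing, so $\pi_{hv}=\pi_h-\PP(M\ge2)$.
Hence
\begin{equation}\label{eq:watts}
\pi_{hv}=G_1-2G_2+2G_3,\qquad \EE N=G_1+G_3 .
\end{equation}
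Eliminating $G_3$ recovers the known relation
$2\,\EE N=\pi_h+\pi_{hv}+\frac{\sqrt3}{2\pi}\log\frac1{1-\eta}$ of
\cite{Maier}. Watts' formula is
$\pi_{hv}=\pi_h-2\lambda\,\eta\,{}_3F_2(1,1,\frac43;2,\frac53;\eta)$, and
together with \eqref{eq:watts} it gives
\[
G_3=\lambda\Bigl[\log\frac1{1-\eta}
-\eta\,{}_3F_2\bigl(1,1,\tfrac43;2,\tfrac53;\eta\bigr)\Bigr]
=\frac\lambda{10}\bigl(\eta^2+\eta^3+\cdots\bigr).
\]
Both coefficients can be checked directly from \eqref{eq:explicit}. The first
is $A_3$. For the second, Aomoto's formula \cite{FW} says that the mean of
$\sum_kt_k$ under the Selberg weight is
$n(\alpha+(n-1)\rho)/(\alpha+\beta+2(n-1)\rho)$. The ratio of the two
coefficients is then
$-\frac13-\frac13+(\frac23+\frac23)\cdot\frac54=1$, as required.

Shchur and Kosyakov \cite{SK} simulated bond percolation on the square
lattice in a square, where $\eta=1/2$. They found
\[
\PP(N\ge2)=0.00658(3),\qquad \PP(N\ge3)=1.48(21)\times10^{-6}.
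\]
Theorem~\ref{thm:main} gives $\PP(N\ge3)=G_5-2G_7+G_9-G_{11}+G_{13}$.
Aomoto's formula gives $G_5=A_5\eta^5(1+\frac52\eta+O(\eta^2))$, and
$\eta=16e^{-\pi L}(1-8e^{-\pi L}+\cdots)$. Therefore
\[
\PP(N\ge3)=\frac{16^5}{11200\,\pi^2}\;e^{-5\pi L}
\bigl(1+O(e^{-2\pi L})\bigr).
\]
At $L=1$ the leading term is $1.43\times10^{-6}$. The known value
$\pi_{hv}(\frac12)=\frac14+\lambda\log\frac{27}{16}$ \cite{Maier} gives
$G_3(\frac12)=\lambda\log\frac{3\sqrt3}2-\frac18=0.0065982\ldots$, and so, to
the same order, $\PP(N\ge2)\approx0.006597$. We have not bounded the error in
keeping only the leading term, but both values lie within the quoted errors
of the simulation.

This comparison assumes universality, since we have stated our results only
for the triangular lattice. The evaluation of $K^j1$ is a theorem about
$\SLE$, however. It gives the law of $N$ in any model for which the
probabilities of $j$ alternating crossings are shown to converge to $K^j1$.

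One point we have left open. Watts arrived at $\pi_{hv}$ through a null
vector at level five in the Virasoro Verma module of weight and central
charge zero. It is natural to ask whether the $G_j$ with $j\ge4$ satisfy the
equations that come from the higher null vectors. Our argument neither uses
nor proves this.

\section{Conclusions}

We have expressed the law of the number of disjoint crossings of a critical
rectangle, and the law of the number of crossing clusters, through one
sequence of convergent Coulomb gas integrals. Both screening charges occur in
them, one on each of the two sides to be joined. The formulae for $\pi_h$,
$\pi_{hv}$ and $\EE N$ involve only $G_1$, $G_2$ and $G_3$, and the remaining
integrals give the rest of the distribution.

\end{document}
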